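\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[vlined,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}

\title{Weighted $k$-Set Packing within $(\sqrt{k}+1)^2/4$,\\ and below $3/2$ for $k=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weighted $k$-set packing, which asks for a heaviest disjoint subfamily of a family of weighted sets of size at most $k$. For every fixed $k$ we give a deterministic polynomial time algorithm with approximation factor $(\sqrt k+1)^2/4+\e$, and we refine it to reach $k/4+O(k^{0.43})$. The best previous bound was $k/4+O(k\log\log k/\log k)$, due to Hajiaghayi and Mittal, and the constant $1/4$ is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$. For unit weights our additive term is $O(k^\e)$, where $O(\sqrt k)$ was known. These results extend to maximum weight independent set in $(k+1)$-claw free graphs.

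A second algorithm gives a factor of $1.499$ for weighted 3-set packing, improving on the factor $3/2+\e$ of Wang, Yu and Yu. Together, the two algorithms attain a factor below $k/2$ for every $k\ge3$.
\end{abstract}

\section{Introduction}
An instance of weighted $k$-set packing is a list of $n$ weighted sets, each of size at most $k$, and we look for pairwise disjoint sets of the largest total weight. The case $k=2$ is weighted matching, while $k=3$ already contains the NP-hard 3-dimensional matching problem. Joining every two intersecting sets by an edge gives the \emph{conflict graph}, whose independent sets are the packings. This graph is \emph{$(k+1)$-claw free}: no vertex has $k+1$ pairwise non-adjacent neighbors. Throughout, $k$ is a constant and approximation factors are at least $1$.

For a long time the best algorithms were local searches. With unit weights, Hurkens and Schrijver~\cite{HS} obtained $k/2+\e$, and Cygan~\cite{Cy} and F\"urer and Yu~\cite{FY} obtained $(k+1)/3+\e$. With general weights, Berman~\cite{Be} obtained $(k+1)/2+\e$ by searching with respect to the squared weights. Neuwohner~\cite{Ne21} was the first to improve on this. Thiery and Ward~\cite{TW} then showed that larger exchanges give $1.786$ for $k=3$ and $k/2+1/6+o(1)$ as $k$ grows.

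Both of their bounds have since been improved. For $k=3$, the factor was lowered to $\sqrt3+\e$ by Thiery~\cite{Th}, to $1.6908$ by Tong and Xu~\cite{TX}, and to $3/2+\e$ by Wang, Yu and Yu~\cite{WYY}. For large $k$, the coefficient of $k$ was lowered to $0.4986$ by Neuwohner~\cite{Ne23}, to $0.4621$ by Singer and Thiery~\cite{ST}, and to $1-1/\sqrt3\approx0.4226$ by Taziki and Zenklusen~\cite{TZ}. Very recently, Hajiaghayi and Mittal~\cite{HM} and Hu, Ma, Wu, Zhang and Chen~\cite{Hu} both showed that the right coefficient is $1/4$, unless $\mathsf{NP}\subseteq\mathsf{BPP}$. The algorithm of~\cite{Hu} has factor $(1/4+\e)k+O_\e(1)$. That of~\cite{HM} has factor $k/4+O(\sqrt k)$ for unit weights, but only $k/4+O(k\log\log k/\log k)$ in general.

\subsection*{Our Results}
We improve the known guarantees both for large $k$ and for $k=3$.

\begin{theorem}[Summary]\label{thm:main}
For every fixed $k\ge3$ and $\e>0$, there are deterministic polynomial time algorithms with the following approximation factors.
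\begin{enumerate}
\item[(i)] $(\sqrt k+1)^2/4+\e$ for maximum weight independent set in $(k+1)$-claw free graphs, and hence for weighted $k$-set packing.
\item[(ii)] $k/4+O_\e(k^{3/7+\e})$ for the same problems, and $k/4+O_\e(k^{\e})$ if all weights are equal.
\item[(iii)] $1.499$, $1.994$ and $2.488$ for weighted $k$-set packing with $k=3$, $4$ and $5$, respectively.
\end{enumerate}
\end{theorem}

Table~\ref{tab:ratio} lists the factors for small $k$. The factor in (i) is below $k/2$ for $k\ge6$, below $(1-1/\sqrt3)k$ for $k\ge12$, and below the unweighted factor $(k+1)/3$ for $k\ge34$. We do not reach $(k+1)/3$ for smaller $k$, and with general weights we do not reach the additive term $O(k^\e)$. Also, the degree of our running times depends on $k$ and $\e$, whereas in the set packing algorithms of~\cite{HM,Hu} it is independent of $k$.

\begin{table}[h]\centering
\begin{tabular}{lcccccccc}\toprule
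$k$ & 3&4&5&6&7&8&9&10\\\midrule
Thiery and Ward~\cite{TW} &1.786&2.249&2.731&3.219&3.711&4.206&4.701&5.198\\
Theorem~\ref{thm:main} &1.499&1.994&2.488&2.975&3.323&3.665&4.001&4.332\\\bottomrule
\end{tabular}
\caption{Approximation factors for small $k$. The previous record for $k=3$ is $3/2+\e$~\cite{WYY}.}\label{tab:ratio}
\end{table}

Parts (i) and (ii) use the framework of Hajiaghayi and Mittal~\cite{HM}. They solve a linear relaxation, maintain a fractional vector with a quadratic potential, and repeatedly commit to a small independent set whose neighborhood is cheap to delete. They find this set by a descent, in which each set is sampled from the neighborhood of the previous one. With weights, their descent splits each set into parts of equal weight, and this causes their larger error term.

We keep their relaxation and their sampling step, and make two changes (Section~\ref{sec:covers}). First, our potential charges a conflict by the geometric mean of the two weights, in place of the arithmetic mean. Second, we follow a whole weighted family of sets, which we call a \emph{cover}, in place of a single set. This lets us choose the sampling rate separately at each vertex, and no weight classes are needed. A cover also treats all vertices evenly. In Section~\ref{sec:further} we use this to let the potential change as the algorithm runs, which gives part (ii).

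Part (iii) is proved in Section~\ref{sec:small} by a different method. We maintain many solutions at once, so that each vertex is used in proportion to a fractional solution. Conflicts between the fractional solution and our solutions then become symmetric. We deduce that either small exchanges already beat $k/2$, or conflicting vertices have nearly equal weights. In the second case an unweighted algorithm makes progress.

\subsection*{Further related work}
Hardness linear in $k$ was first shown by Lee, Svensson and Thiery~\cite{LST} for set packing, and by Lee and Manurangsi~\cite{LM} for claw free graphs. Chan and Lau~\cite{CL} gave a polynomial size relaxation with integrality gap at most $(k+1)/2$ for unit weights. Quadratic potentials for independent sets go back to Motzkin and Straus~\cite{MS}. Our use of square roots of the weights is related to the effective weights of~\cite{Hu}.

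Section~\ref{sec:small} borrows several ideas. Filling vertex quotas with locally optimal independent sets resembles the proof of the fractional version of Reed's conjecture~\cite{MR} and the convex decompositions of Carr and Vempala~\cite{CV}. Running an unweighted algorithm on sets of similar weight is due to Neuwohner~\cite{Ne23}. The certificate of local optimality in Lemma~\ref{lem:small} is that of Wang, Yu and Yu~\cite{WYY}, and the round-or-cut method is due to Carr, Fleischer, Leung and Phillips~\cite{CFLP}.

\section{Preliminaries}\label{sec:prelim}
Let $G=(V,E)$ be a $(k+1)$-claw free graph on $n$ vertices, with weights $w_v\ge0$. We scale the largest weight to $1$, so the optimum $\opt$ is at least $1$. We write $u\sim v$ if $u=v$ or $uv\in E$, and $N[X]=\{u: u\sim v\text{ for some }v\in X\}$. Sums over $u\sim v$ run over ordered pairs, including $u=v$. An independent set has at most $k$ vertices in any $N[v]$. For a vector $y$ we write $y(X)=\sum_{v\in X}y_v$, and for a number $a$ we write $a^+=\max\{a,0\}$. The notation $o(1)$ refers to $n\to\infty$ with $k$ and all accuracy parameters fixed. Instances of bounded size are solved by enumeration.

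For a constant $b$, we use the following relaxation from~\cite{HM}. Maximize $\sum_v w_vx_v$ over $x\in[0,1]^V$, subject to the condition that for each nonempty independent set $P$ with $|P|\le b$, some random independent subset of $N[P]$ contains each $v\in N[P]$ with probability $x_v$. Such subsets have at most $kb$ vertices, so this is a linear program of polynomial size. Its value is at least $\opt$, and $x(N[v])\le k$ for all $v$. By discarding vertices at random, we can realize on $N[P]$ any smaller marginals as well.

Fix an optimal $x$, and delete the vertices with $w_v<n^{-2}$ or $x_v<n^{-2}$. Choose rationals $\omega_v$ with $(1-1/n)\sqrt{w_v}\le\omega_v\le\sqrt{w_v}$, taking $\omega_v=1$ for unit weights. Then $\omega_v\ge1/(2n)$ and
\begin{equation}\label{eq:init}
X\triangleq\sum_v\omega_v^2x_v\ge(1-o(1))\opt,\qquad \sum_{u\sim v}\omega_u\omega_vx_ux_v\le\sum_{u\sim v}\omega_v^2x_ux_v\le kX.
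\end{equation}

Our algorithm maintains a vector $y\ge0$ and a potential of the form
\[
\Phi(y)=\sum_v\varphi_v(y_v)-\sum_{u\sim v}y_uy_v,
\]
where each $\varphi_v$ is concave and differentiable and $\varphi_v(0)=0$. Whenever $y$ is fixed, all vertices and neighborhoods are taken within its support. Let $L_v=y(N[v])$ and $\zeta=n^{-6}$. We call $y$ \emph{stable} if $|\varphi_v'(y_v)-2L_v|\le2\zeta$ on its support. For stable $y$ we define
\[
h_v=\frac{\varphi_v(y_v)}{y_v}-2L_v+2\zeta,\qquad M_v=L_v+h_v,\qquad
\cost(P)=\sum_{\substack{u,v\in N[P]\\u\sim v}}y_uy_v+\sum_{v\in N[P]}h_vy_v.
\]
Concavity gives $h_v\ge0$. Algorithm~\ref{alg:round} is the rounding procedure; Appendix~\ref{app:time} shows that it takes polynomial time.

\begin{algorithm}[t]
\caption{Rounding with a quadratic potential}\label{alg:round}
$A\gets\emptyset$, and $y\gets$ the starting vector\;
\While{true}{
increase $\Phi$ by small steps, never enlarging the support, until $y$ is stable\;
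\lIf{$y=0$}{\Return{$A$}}
choose a nonempty independent set $P$ in the support, with $|P|\le b$, that minimizes $\cost(P)/\sum_{v\in P}\omega_v^2$\;
$A\gets A\cup P$, and $y_v\gets0$ for all $v\in N[P]$\;
}
\end{algorithm}

\begin{definition}[Cover]
A \emph{cover} of $y$ assigns a number $\nu(P)\ge0$ to each nonempty independent set $P$ in the support, so that $\sum_{P\ni v}\nu(P)=y_v$ for every $v$. Its \emph{width} is the largest $|P|$ with $\nu(P)>0$. We write
\[
r_v=\sum_{P:\,v\in N[P]}\nu(P),\qquad r_{uv}=\sum_{P:\,u,v\in N[P]}\nu(P),\qquad \cost(\nu)=\sum_P\nu(P)\cost(P).
\]
\end{definition}
Every cover satisfies $r_v\le L_v$ and
\begin{equation}\label{eq:cost}
\cost(\nu)=\sum_{u\sim v}y_uy_vr_{uv}+\sum_vy_vh_vr_v.
\end{equation}
Covers appear only in the analysis, through the next lemma.

\begin{lemma}\label{lem:frame}
Suppose that every stable $y\ne0$ has a cover $\nu$ of width at most $b$ with $\cost(\nu)\le c\sum_vy_v\omega_v^2$. Then Algorithm~\ref{alg:round} returns an independent set of weight at least $\Phi_0/c$, where $\Phi_0$ is the starting potential.
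\end{lemma}
\begin{proof}
The sum $\sum_P\nu(P)\sum_{v\in P}\omega_v^2$ equals $\sum_vy_v\omega_v^2$, so each chosen set has $\cost(P)\le c\,w(P)$. Setting $y$ to zero on $N[P]$ lowers $\Phi$ by exactly
\[
\sum_{v\in N[P]}\bigl(\varphi_v(y_v)-2y_vL_v\bigr)+\sum_{u,v\in N[P],\,u\sim v}y_uy_v\le\cost(P).
\]
No other step lowers $\Phi$, and the final potential is $0$. The output is independent because $N[P]$ never returns to the support.
\end{proof}

\section{An Improved Algorithm Using Covers}\label{sec:covers}
Fix a stable $y\ne0$. Our aim is a cover whose cost is about $\frac14\sum_vy_vM_v^2$. From any cover we will build a second one, by sampling new sets inside the neighborhoods of the old ones. If the first cover is expensive, these neighborhoods contain many conflicts. The new sets then reach few vertices outside them, so the second cover has small values $r_v$. A cover whose values $r_v$ are nearly minimal must therefore be cheap.

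The construction has two parameters at each vertex, a threshold $m_v$ and a rate $\alpha_v$. We require
\begin{equation}\label{eq:param}
0<m_v\le2M_v\qquad\text{and}\qquad y_v\le\alpha_vm_vx_v.
\end{equation}
Given a cover, we set
\[
g_v=\max\{r_v,m_v\},\qquad a_v=\max\{\alpha_u: g_u<2g_v\}.
\]
In this section all rates will be equal, so that $a_v=\alpha_v$. Unequal rates are needed in Section~\ref{sec:further}.

\subsection{Constructing a second cover}
\begin{lemma}\label{lem:child}
Let $\nu$ be a cover of width at most $b'\le b$. There is a cover $\hat\nu$ of width at most $kb'$ whose values $\hat r_v$ satisfy
\[
\sum_{u\sim v}y_uy_vr_{uv}\le\sum_vy_vg_v\,(L_v+a_vr_v-\hat r_v).
\]
\end{lemma}
\begin{proof}
For each $P$ with $\nu(P)>0$ and each $z\in[0,\max_u\alpha_u)$, let $Q_{P,z}$ be a random independent subset of $N[P]$. It contains $u\in N[P]$ with probability $y_u/(\alpha_ug_u)$ if $z<\alpha_u$, and with probability $0$ otherwise. These probabilities are at most $x_u$ by~\eqref{eq:param}, so the relaxation provides such a set, and $|Q_{P,z}|\le kb'$. Give each nonempty set $Q$ the value
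\[
\sum_P\nu(P)\int\Pr[Q_{P,z}=Q]\,dz.
\]
The sets containing $u$ receive $y_ur_u/g_u\le y_u$ in total. Adding the missing amount to the singleton $\{u\}$ gives a cover $\hat\nu$.

Fix $v$. If we bound the indicator of $v\in N[Q]$ by $|Q\cap N[v]|$ for every set, we get $\hat r_v\le L_v$. For the pairs $(P,z)$ with $v\in N[P]$ and $z<a_v$, we use the bound $1$ instead. These pairs then contribute at most $a_vr_v$. In the first bound, each $u\sim v$ with $\alpha_u\le a_v$ contributed exactly $y_ur_{uv}/g_u$ through these pairs. This applies whenever $g_u<2g_v$, so
\[
\hat r_v\le L_v+a_vr_v-\sum_{u\sim v:\ g_u<2g_v}\frac{y_ur_{uv}}{g_u}.
\]
Multiply by $y_vg_v$ and sum over $v$. It remains to check that
\[
\sum_{u\sim v:\ g_u<2g_v}y_uy_vr_{uv}\frac{g_v}{g_u}\ge\sum_{u\sim v}y_uy_vr_{uv}.
\]
The terms with $u=v$ agree. Take adjacent $u,v$ with $g_u\le g_v$. If $g_v<2g_u$, both orders appear on the left, and $g_v/g_u+g_u/g_v\ge2$. Otherwise one order appears, and $g_v/g_u\ge2$.
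\end{proof}

\subsection{Choosing the first cover}
\begin{lemma}\label{lem:cheap}
Let $0<\e\le1$, $J=\lceil4/\e^2\rceil$ and $b=k^J$. For any parameters satisfying~\eqref{eq:param}, there is a cover $\nu$ of width at most $b$ with
\[
\cost(\nu)\le\sum_vy_v\bigl(B_v+\e M_v^2\bigr),\qquad\text{where } B_v=g_v(L_v-r_v)+h_vr_v+a_vg_vr_v.
\]
\end{lemma}
\begin{proof}
Let $\Gamma=\sum_vy_vM_v^2$, and for a cover define
\[
\Psi(\nu)=\sum_vy_v\int_0^{r_v}\max\{s,m_v\}\,ds.
\]
Since $r_v\le M_v$ and $m_v\le2M_v$, we have $0\le\Psi\le2\Gamma$. The covers of width at most $k^j$ form a polytope, which contains the cover by singletons. Let $\Psi_j$ be the minimum of $\Psi$ over it. The values $\Psi_j$ do not increase, so some $j<J$ has $\Psi_j-\Psi_{j+1}\le2\Gamma/J\le\e^2\Gamma/2$. Let $\nu$ attain $\Psi_j$, and let $\hat\nu$ be given by Lemma~\ref{lem:child}.

The cover $(1-\e)\nu+\e\hat\nu$ has width at most $k^{j+1}$. The integrand in $\Psi$ is $1$-Lipschitz and equals $g_v$ at $s=r_v$, and $|\hat r_v-r_v|\le M_v$. Hence
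\[
-\frac{\e^2}2\Gamma\le\Psi\bigl((1-\e)\nu+\e\hat\nu\bigr)-\Psi(\nu)\le\e\sum_vy_vg_v(\hat r_v-r_v)+\frac{\e^2}2\Gamma.
\]
Thus $\sum_vy_vg_v\hat r_v\ge\sum_vy_vg_vr_v-\e\Gamma$. Substituting this in Lemma~\ref{lem:child} and using~\eqref{eq:cost} gives the claim.
\end{proof}

\subsection{Combining the Bounds}
\begin{theorem}\label{thm:basic}
Let $\ell\ge1$ be rational, and let $\e$ and $b$ be as in Lemma~\ref{lem:cheap}. Take $\varphi_v(y_v)=2\omega_vy_v-\ell y_v^2/x_v$ and start from $y_v=\omega_vx_v/(k+\ell)$. Then Algorithm~\ref{alg:round} has approximation factor
\[
(k+\ell)\Bigl(\frac{\ell+1}{4\ell}+\e\Bigr)+o(1).
\]
\end{theorem}
\begin{proof}
By~\eqref{eq:init}, the starting potential is at least $2X/(k+\ell)-(k+\ell)X/(k+\ell)^2=X/(k+\ell)$.

Let $y\ne0$ be stable, so that $|\omega_v-L_v-\ell y_v/x_v|\le\zeta$. Then $h_v\ge\ell y_v/x_v$ and $M_v\le\omega_v+3\zeta=(1+o(1))\omega_v$. Take all rates equal to $\alpha=1/(\ell+1)$, and take $m_v=h_v/(1-\alpha)$. Then~\eqref{eq:param} holds, since $\alpha\le1/2$ and $\alpha m_v=h_v/\ell$. In Lemma~\ref{lem:cheap} we have $B_v=g_v(L_v-(1-\alpha)r_v)+h_vr_v$, so
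\[
B_v=r_v\bigl(M_v-(1-\alpha)r_v\bigr)\ \text{ if }g_v=r_v,\qquad B_v=\frac{h_vL_v}{1-\alpha}\ \text{ if }g_v=m_v.
\]
Both expressions are at most $\frac{M_v^2}{4(1-\alpha)}=\frac{\ell+1}{4\ell}M_v^2$. Lemma~\ref{lem:frame} therefore applies with $c=\frac{\ell+1}{4\ell}+\e+o(1)$.
\end{proof}

\section{Further improving the bound}\label{sec:further}
Theorem~\ref{thm:basic} loses a relative amount $\ell/k$ at the start, and a relative amount $1/\ell$ in each step. The second loss comes from the rate $\alpha$, which has to accommodate the ratios
\[
\rho_v=\frac{y_v}{x_v\omega_v}.
\]
These can be as large as $1/\ell$, but they start near $1/k$. We now hold them down by a soft cap that rises over time, and we pay for a high rate only after the cap has risen. A cover deletes $v$ at a rate of order $\omega_v$, so we raise the cap of $v$ at speed $\omega_v$.

Fix a small constant $\eta\in(0,1/13)$. Let $C=4+13\eta$ for general weights and $C=1$ for unit weights. Set
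\[
\gamma=1-\eta,\qquad\xi=\gamma/C,\qquad\ell=k^{(1-\xi)/(2-\xi)},\qquad K=160/\eta^2,\qquad\sigma_0=K\ell/k.
\]
For a time $t\ge0$, define the \emph{cap} $c_v$ and the \emph{discount} $\sigma_v$ by
\[
s_v=\min\{t\omega_v,\ln(k/\ell)\},\qquad c_v=e^{s_v}/k,\qquad\sigma_v=\sigma_0e^{\gamma s_v}.
\]
We have $\sigma_v\le K(\ell/k)^\eta$ and $\ell\le\sqrt k$. So for $k$ large in terms of $\eta$, which we assume from now on,
\begin{equation}\label{eq:large}
\sigma_0\le\sigma_v\le\eta/4\qquad\text{and}\qquad5/\ell\le\eta^2/4.
\end{equation}
The potential now depends on $t$, through
\[
\varphi_v(y_v)=2(1-\sigma_v)\omega_vy_v-\frac{\ell y_v^2}{x_v}-\frac{\eta}{c_vx_v}\bigl((y_v-c_vx_v\omega_v)^+\bigr)^2.
\]
Let $\delta_v=\eta(1-c_v/\rho_v)^+\in[0,\eta]$, which measures how far $v$ exceeds its cap.

\begin{lemma}\label{lem:stable}
If $y$ is stable, then on its support
\[
\rho_v\le\min\{1/\ell,\,2c_v/\eta\},\qquad L_v\le\omega_v,\qquad M_v=(1-\sigma_v+\delta_v+o(1))\,\omega_v.
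\]
Moreover, whenever all $\rho_v\le1/\ell$, the right derivative of $\Phi$ in $t$ is at least $2D$, where $D=\sum_vy_v\omega_v^2(\delta_v-\gamma\sigma_v)$.
\end{lemma}
\begin{proof}
Stability says that
\begin{equation}\label{eq:kkt}
\frac{L_v}{\omega_v}+\ell\rho_v+\frac{\eta(\rho_v-c_v)^+}{c_v}=1-\sigma_v+o(1).
\end{equation}
The right side is below $1$, which gives the bounds on $\rho_v$ and $L_v$. Next,
\[
\frac{\varphi_v(y_v)}{y_v\omega_v}=2(1-\sigma_v)-\ell\rho_v-\frac{\eta((\rho_v-c_v)^+)^2}{c_v\rho_v}.
\]
Substituting this and~\eqref{eq:kkt} into $M_v=\varphi_v(y_v)/y_v-L_v+2\zeta$ gives the formula for $M_v$.

Finally,
\[
\frac{\partial\varphi_v}{\partial s_v}\ge-2\gamma\sigma_v\omega_vy_v+2\eta\omega_v(y_v-c_vx_v\omega_v)^+=2\omega_vy_v(\delta_v-\gamma\sigma_v).
\]
If $s_v<\ln(k/\ell)$, then $s_v$ grows at speed $\omega_v$. Otherwise $\varphi_v$ no longer changes. In that case $c_v=1/\ell$ gives $\delta_v=0$, so the term of $v$ in $D$ is negative.
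\end{proof}

We add one kind of step to Algorithm~\ref{alg:round}. If $y$ is stable and $D>\zeta$, we advance $t$ slightly, which increases $\Phi$, and restore stability. A set $P$ is chosen only when $y$ is stable and $D\le\zeta$. Lemma~\ref{lem:frame} then needs covers only for such states.

\begin{theorem}\label{thm:refined}
Take $\e=\eta\sigma_0/32$ and $b$ as in Lemma~\ref{lem:cheap}, and start from $t=0$ and $y_v=(1-\sigma_0)\omega_vx_v/(k+\ell)$. Then the modified algorithm has approximation factor $k/4+O_\eta(\ell)$.
\end{theorem}
\begin{proof}
Initially no vertex exceeds its cap, so~\eqref{eq:init} gives $\Phi_0\ge(1-\sigma_0)^2X/(k+\ell)$. Since $(k+\ell)/(1-\sigma_0)^2=k+O_\eta(\ell)$, it suffices to apply Lemma~\ref{lem:frame} with $c=1/4$.

Let $y\ne0$ be stable with $D\le\zeta$. The left side of~\eqref{eq:kkt} is $O(n^3)\sum_uy_u$, so $\sum_uy_u=\Omega(n^{-3})$ and $\sum_vy_v\omega_v^2=\Omega(n^{-5})$. Therefore
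\begin{equation}\label{eq:avg}
\sum_vy_v\omega_v^2\delta_v\le(\gamma+o(1))\sum_vy_v\omega_v^2\sigma_v.
\end{equation}
Lemma~\ref{lem:stable} and~\eqref{eq:large} give $(1-\eta)\omega_v\le M_v\le(1+\eta)\omega_v$. Apply Lemma~\ref{lem:cheap} with $m_v=M_v/4$ and $\alpha_v=y_v/(m_vx_v)\le5\rho_v$. We claim that
\begin{equation}\label{eq:B}
B_v\le M_v^2/4+\eta\sigma_v\omega_v^2/16.
\end{equation}
Note that $g_vr_v\le\omega_v^2$. We distinguish two cases.

Suppose first that $g_v>(1/2+\eta)\omega_v$. Then $g_v=r_v$ and $r_v-M_v/2\ge\eta\omega_v/2$. As $a_v\le5/\ell\le\eta^2/4$, we get
\[
B_v\le M_v^2/4-(r_v-M_v/2)^2+a_v\omega_v^2\le M_v^2/4.
\]

Suppose next that $g_v\le(1/2+\eta)\omega_v$. We have $g_v(L_v-r_v)+h_vr_v\le M_v^2/4$. Indeed, for $r_v\ge m_v$ the left side is $r_v(M_v-r_v)$, while on $[0,m_v]$ it is linear in $r_v$ and equals $M_vL_v/4$ at $0$. It remains to bound $a_v$. Any $u$ with $g_u<2g_v$ satisfies $(1-\eta)\omega_u/4\le g_u<(1+2\eta)\omega_v$, and so $\omega_u\le C\omega_v$. For unit weights this last inequality is trivial. Hence $s_u\le Cs_v$, and
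\[
\alpha_u\le\frac{10}\eta\min\Bigl\{\frac1\ell,\frac{e^{Cs_v}}k\Bigr\}\le\frac{10}\eta\,\ell^{\xi-1}k^{-\xi}e^{\gamma s_v}=\frac{10}{\eta}\cdot\frac\ell k\,e^{\gamma s_v}=\frac{\eta\sigma_v}{16}.
\]
The second inequality bounds a minimum by a weighted geometric mean, and the next step uses $\ell^{2-\xi}=k^{1-\xi}$. This proves~\eqref{eq:B}.

By Lemma~\ref{lem:stable} and~\eqref{eq:large},
\[
M_v^2/\omega_v^2\le1-(2-\eta/4)\sigma_v+(2+\eta)\delta_v+o(1).
\]
Also $4\e M_v^2\le\eta\sigma_v\omega_v^2/4$. Combining these with~\eqref{eq:B} and~\eqref{eq:avg},
\[
4\cost(\nu)\le\sum_vy_v\omega_v^2\Bigl(1+\sigma_v\bigl(-2+\tfrac34\eta+(2+\eta)\gamma+o(1)\bigr)\Bigr).
\]
Since $(2+\eta)\gamma<2-\eta$, the right side is at most $\sum_vy_v\omega_v^2$.
\end{proof}

\section{Going below $k/2$ for small $k$}\label{sec:small}
In this section $G$ is the conflict graph of a set packing instance, and we do not use the relaxation of Section~\ref{sec:prelim}. We rely on the theorem of Cygan~\cite{Cy} and F\"urer and Yu~\cite{FY}: for every $\beta>(k+1)/3$, unweighted $k$-set packing has a deterministic polynomial time $\beta$-approximation. Fix such a $\beta$, an integer $J$, and a rational $\theta\in(0,1)$ for which
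\[
\kappa\triangleq\tfrac12+3(k-2)(1-\theta)\le k-2.
\]
Let $\Delta=\ln(1/\theta)$.

We will run a local search with respect to auxiliary weights $d_v\ge0$. For an independent set $A$, let $A(v)=A\cap N[v]$. Given an independent set $Y$, the \emph{exchange} $Y$ replaces $A$ by $(A\setminus N[Y])\cup Y$, and its \emph{gain} is $d(Y)-d(A\cap N[Y])$. We use two kinds of exchanges.
\begin{itemize}
\item A \emph{small exchange} is any independent set $Y$ with $|Y|\le k^{2J}$.
\item For $\tau>0$, let $U_\tau$ be the set of $v$ such that $v$ and all of $A(v)$ have $d$-weight in $(\theta\tau,\tau]$. A \emph{window exchange} is the output $Y_\tau$ of the unweighted algorithm on $U_\tau$. There are $O(n)$ distinct sets $U_\tau$.
\end{itemize}
We call $A$ \emph{stuck} if none of these exchanges has gain $n$ or more. Each kind yields an inequality that holds for all independent sets. Both involve the truncated difference
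\[
f(u,v)=\min\{(d_u-d_v)^+,\,(1-\theta)d_u\}.
\]

\subsection{The inequality from small exchanges}
\begin{lemma}\label{lem:small}
If $A$ is stuck, then every independent set $O$ satisfies
\[
\sum_{o\in O}\Bigl[\bigl(2-\kappa(|A(o)|-2)\bigr)d_o+(k-2)\sum_{a\in A(o)}f(o,a)\Bigr]\le\Bigl(k+\frac{k^2}J\Bigr)d(A)+2kn^2.
\]
\end{lemma}
\begin{proof}
Consider the bipartite graph on copies of $O$ and $A$ that joins $o$ to each $a\in A(o)$. Its degrees are at most $k$, and we write $O(a)$ for the neighbors of $a$. Put $d'_o=(d_o-n)^+$. Since $A$ is stuck, $d'(Y)\le d(A\cap N[Y])$ for all $Y\subseteq O$ with $|Y|\le k^{2J}$.

We first build the certificate of~\cite{WYY}. On each edge $oa$ set $F^0_{oa}=0$ and
\[
F^{i+1}_{oa}=\Bigl(d'_o-\sum_{a'\in A(o)\setminus\{a\}}\Bigl(d_{a'}-\sum_{o'\in O(a')\setminus\{o\}}F^i_{o'a'}\Bigr)\Bigr)^+.
\]
By induction, these values do not decrease with $i$. We claim that $\sum_oF^i_{oa}\le d_a$ for all $a$ and $i\le J$. Unfold the recursion into a tree rooted at $a$, keeping a copy of a vertex of $O$ only when its value $F$ is positive. Suppose the tree has $n_v$ copies of each vertex $v$. Then it has at most $k^{2J}$ copies of vertices of $O$, and
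\[
\sum_oF^i_{oa}-d_a=\sum_{o\in O}n_od'_o-\sum_{a'\in A}n_{a'}d_{a'}.
\]
For $a'\in A(o)$, every copy of $o$ is adjacent to a copy of $a'$, and every copy of $a'$ is adjacent to at most one copy of $o$. So $n_{a'}\ge n_o$. For each $j\ge1$, the set $\{o:n_o\ge j\}$ therefore has all its neighbors in $\{a':n_{a'}\ge j\}$, and its $d'$-weight is at most the $d$-weight of that set. Summing over $j$ proves the claim.

By the claim, some $i<J$ has $\sum_{oa}(F^{i+1}_{oa}-F^i_{oa})\le d(A)/J$. Put $F=F^{i+1}$ and $t_a=d_a-\sum_oF^i_{oa}\ge0$. The recursion gives, whenever $A(o)\neq\emptyset$,
\begin{equation}\label{eq:cert}
d'_o\le\sum_{a\in A(o)}F_{oa}+\sum_{a\in A(o)}t_a-\max_{a\in A(o)}t_a.
\end{equation}
Also, the quantities $t_a+\sum_oF_{oa}-d_a$ are nonnegative and sum to at most $d(A)/J$.

We now take a weighted sum of these relations. Let $z_{oa}=k-1$ if $|A(o)|\le2$ and $d_o>d_a$, and let $z_{oa}=1$ otherwise. Let $Z_a=k+\sum_{o\in O(a)}(z_{oa}-1)$. Then $\sum_oz_{oa}\le Z_a\le k^2$, so
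\[
\sum_{o\in O}\sum_{a\in A(o)}(z_{oa}t_a+Z_aF_{oa})\le\sum_aZ_ad_a+\frac{k^2}Jd(A).
\]
Fix $o$ and let $r=|A(o)|$. Using~\eqref{eq:cert} and $Z_a\ge z_{oa}+k-1$, the inner sum is at least
\begin{itemize}
\item $(z_{oa}+k-1)d'_o$ if $A(o)=\{a\}$;
\item $(z_{oa}+z_{oa'})d'_o$ if $A(o)=\{a,a'\}$;
\item $\frac r{r-1}d'_o$ if $r\ge3$, because the largest $t_a$ is at least the average.
\end{itemize}
If $r=0$, then $d'_o=0$. In all cases the inner sum is at least $\bigl(q_r+\sum_a(z_{oa}-1)\bigr)d'_o$, where $q_0=2k$, $q_1=k$, and $q_r=r/(r-1)$ for $r\ge2$. This coefficient is at most $2k$, so replacing $d'$ by $d$ costs at most $2kn^2$. Subtracting $\sum_{oa}(z_{oa}-1)d_a$ from both sides gives
\[
\sum_{o\in O}q_{|A(o)|}d_o+(k-2)\sum_{o:\,|A(o)|\le2}\ \sum_{a\in A(o)}(d_o-d_a)^+\le\Bigl(k+\frac{k^2}J\Bigr)d(A)+2kn^2.
\]
We compare this with the statement term by term. For $r\le2$ we have $2-\kappa(r-2)\le q_r$, because $\kappa\le k-2$. For $r\ge3$, we bound each $f(o,a)$ by $(1-\theta)d_o$ and use $r\le3(r-2)$ to get
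\[
2-\kappa(r-2)+(k-2)(1-\theta)r\le3-r/2\le q_r.\qedhere
\]
\end{proof}

\subsection{The inequality from window exchanges}
\begin{lemma}\label{lem:window}
If $A$ is stuck, then every independent set $O$ satisfies
\[
\sum_{o\in O}\Bigl[(1-\theta)d_o-\sum_{a\in A(o)}\bigl(f(o,a)+\theta f(a,o)\bigr)\Bigr]\le\beta\Delta\,(d(A)+n^2).
\]
\end{lemma}
\begin{proof}
Let $A_\tau=\{a\in A:\theta\tau<d_a\le\tau\}$. The exchange $Y_\tau$ removes only vertices of $A_\tau$, and $|Y_\tau|\ge|O\cap U_\tau|/\beta$. Hence $\theta\tau|O\cap U_\tau|\le\beta(d(A_\tau)+n)$. We integrate this against $d\tau/\tau$, over those $\tau$ with $U_\tau\ne\emptyset$. A positive weight lies in $(\theta\tau,\tau]$ for a set of $\tau$ of measure $\Delta$. If $d_o^{\min}$ and $d_o^{\max}$ are the extreme weights in $\{o\}\cup A(o)$, we obtain
\[
\sum_{o\in O}(d_o^{\min}-\theta d_o^{\max})^+\le\beta\Delta\,(d(A)+n^2).
\]
It remains to bound the bracket in the statement by $(d_o^{\min}-\theta d_o^{\max})^+$. If some $a\in A(o)$ has $d_a<\theta d_o$ or $d_o<\theta d_a$, then $f(o,a)+\theta f(a,o)\ge(1-\theta)d_o$, and the bracket is at most $0$. Otherwise no difference is truncated, so $d_o^{\min}\ge d_o-\sum_af(o,a)$ and $d_o^{\max}\le d_o+\sum_af(a,o)$.
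\end{proof}

\subsection{Combining the Bounds}
Define
\begin{equation}\label{eq:estar}
\chi=\frac{1-\theta-2\beta\Delta/k}{(1+\theta)(1+\kappa)/(k-2)+\beta\Delta/k}.
\end{equation}
The next lemma either rounds a fractional vector or separates it from all independent sets.

\begin{lemma}\label{lem:cut}
Let $0<\lambda^*<\min\{1,(2+\chi)/k\}$, and let $J$ be a large enough constant. Given $x\in[0,1]^V$ with $x(N[v])\le k$ for all $v$, we can find in polynomial time either an independent set of weight at least $\lambda^*\sum_vw_vx_v-o(\opt)$, or a linear inequality that is violated by $x$ and satisfied by all independent sets.
\end{lemma}
\begin{proof}
Delete the vertices with $x_v<n^{-2}$. They contribute at most $\opt/n$ to $\sum_vw_vx_v$, and they will have coefficient $0$ in the inequality.

We keep $p=n^9$ independent sets $A_1,\dots,A_p$, initially empty, and proceed in rounds $j=1,\dots,\lfloor\lambda^*p\rfloor$. In round $j$, the weight $d_v$ is the \emph{deficit} of $v$: the quota $\lfloor jx_v\rfloor$ minus the number of sets containing $v$. While some $A_i$ is not stuck, we apply to it an exchange of gain at least $n$ and update the deficits. We leave vertices of deficit $0$ out of the exchange. This does not lower its gain, and it keeps all deficits nonnegative. Each exchange changes $\sum_vd_v^2$ by at most $-2n+n$. When all sets are stuck, we stop if some $d_v>n^5$, and otherwise start the next round.

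Every round thus begins with all $d_v\le n^5+1$. It has polynomially many steps, and throughout it $d_v\le\sqrt n\,(n^5+1)\le n^6$. Let $\lambda=j/p$, and let $\mu_v$ be the fraction of the sets that contain $v$. Then
\begin{equation}\label{eq:prop}
(\lambda-2/n)\,x_v\le\mu_v\le\lambda x_v\qquad\text{for all }v.
\end{equation}
If all rounds are completed, the heaviest $A_i$ has the required weight.

Suppose that we stop, so that $W=\sum_vd_vx_v>n^3$. Add $(1+\theta)/(k-2)$ times the inequality of Lemma~\ref{lem:small} to that of Lemma~\ref{lem:window}, and average over $A=A_1,\dots,A_p$. The result is linear in the indicator vector of $O$ and holds for every independent set. We evaluate it at $x$. Put $T=\lambda\sum_{u\sim v}x_ux_vf(u,v)$, and note that $\sum_{u\sim v}x_ux_vf(u,v)\le kW$. By~\eqref{eq:prop}, the averages over $A$ satisfy
\begin{align*}
\mathbb E\,d(A)&\le\lambda W,&\mathbb E\sum_vx_v\sum_{a\in A(v)}f(v,a)&=T-o(W),\\
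\mathbb E\sum_vx_vd_v|A(v)|&\le k\lambda W,&\mathbb E\sum_vx_v\sum_{a\in A(v)}f(a,v)&=T-o(W).
\end{align*}
The two sums on the right agree because $\sim$ is symmetric and $\mu$ is nearly proportional to $x$. So the terms involving $f$ cancel, up to $o(W)$. After dividing by $W$, the left side of the inequality exceeds its right side by at least
\[
1-\theta-\beta\Delta\lambda-\frac{1+\theta}{k-2}\Bigl((1+\kappa)(k\lambda-2)+\frac{k^2}J\Bigr)-o(1).
\]
Without the terms $k^2/J$ and $o(1)$, this expression is decreasing in $\lambda$ and vanishes at $\lambda=(2+\chi)/k$. Since $\lambda\le\lambda^*$, it is positive for large $J$ and $n$.
\end{proof}

\begin{theorem}\label{thm:small}
If $0<\chi<1$, then for every $\e>0$ weighted $k$-set packing has a deterministic polynomial time approximation algorithm with factor $k/(2+\chi)+\e$.
\end{theorem}
\begin{proof}
Let $\mathcal P$ be the convex hull of the independent sets. For a small $\e'>0$, let $\mathcal P'$ consist of its points of weight at least $(1-\e')\opt$. It contains a translate of $\e'\mathcal P$, so its volume is at least $(\e')^n/n!$. We run the ellipsoid method~\cite{GLS}, starting from a ball that contains $[0,1]^V$.

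If the current center $x$ violates $0\le x\le1$ or $x(N[v])\le k$, we cut with the violated constraint. Otherwise we apply Lemma~\ref{lem:cut}. If it returns an inequality, we cut with that. If it returns an independent set, we record the set and keep the half-space of points whose weight is at least that of $x$.

After polynomially many steps the ellipsoid is smaller than $\mathcal P'$, so some cut has removed a point of $\mathcal P'$. This can only be a cut of the last kind, at a center of weight more than $(1-\e')\opt$. The set recorded there has weight at least $(\lambda^*(1-\e')-o(1))\opt$. We return the heaviest recorded set, and take $\lambda^*$ close to $(2+\chi)/k$.
\end{proof}

\section{Our final guarantees}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), apply Theorem~\ref{thm:basic} with $\ell$ close to $\sqrt k$ and a small enough accuracy parameter. At $\ell=\sqrt k$ we have $(k+\ell)(\ell+1)/(4\ell)=(\sqrt k+1)^2/4$.

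For (ii), apply Theorem~\ref{thm:refined}. As $\eta\to0$, the parameter $\xi$ tends to $1/4$ for general weights and to $1$ for unit weights. The exponent $(1-\xi)/(2-\xi)$ of $\ell$ tends to $3/7$ and to $0$, respectively. The finitely many $k$ for which~\eqref{eq:large} fails are covered by (i).

For (iii), apply Theorem~\ref{thm:small} with the values of $\theta$ in Table~\ref{tab:small}. In each row $\kappa\le k-2$. The table evaluates~\eqref{eq:estar} at $\beta=(k+1)/3$. Its inequalities are strict, so they persist for slightly larger $\beta$.
\end{proof}

\begin{table}[h]\centering
\begin{tabular}{cccccc}\toprule
$k$&$\beta$&$\theta$&$\kappa$&$\chi$&$k/(2+\chi)$\\\midrule
3&$4/3$&0.90&0.8&$>0.00183$&$<1.4987$\\
4&$5/3$&0.85&1.4&$>0.00636$&$<1.9937$\\
5&$2$&0.80&2.3&$>0.01038$&$<2.4872$\\\bottomrule
\end{tabular}
\caption{Parameters for Theorem~\ref{thm:small}.}\label{tab:small}
\end{table}

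\section{Conclusion and Future directions}
We have shown that weighted $k$-set packing can be approximated within $(\sqrt k+1)^2/4+\e$, that the additive term beyond $k/4$ can be made polynomially smaller than $\sqrt k$, and that $3/2$ is not a barrier for $k=3$. Two natural questions remain open.

The first is whether the additive term $O(k^\e)$ can be attained with general weights. Weights affect our exponent only through the constant $C$ of Section~\ref{sec:further}: a vertex may have to pay for the rates of vertices whose caps rise about four times as fast as its own. The second is whether the factor $(k+1)/3+\e$ can be attained with weights for $3\le k\le33$, and in particular $4/3+\e$ for $k=3$. Our gain below $3/2$ is small because a window exchange discards every vertex that has a conflict outside its window.

\appendix
\section{Bounding the number of steps of Algorithm~\ref{alg:round}}\label{app:time}
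We keep all $y_v$, and the time $t$ of Section~\ref{sec:further}, on the grid of multiples of $\tau=n^{-9}$. Rounding the starting vector down to this grid lowers $\Phi$ by at most $2n\tau=o(1)$, since all nonlinear terms of $\Phi$ are nonincreasing in $y$.

If $y$ is not stable, some $v$ in its support has $|\partial\Phi/\partial y_v|>2\zeta$. We move $y_v$ by $\tau$ in the direction of this derivative. As $x_v\ge n^{-2}$, the derivative changes by $O(n^2\tau)\le\zeta$ along the way, so $\Phi$ grows by at least $\tau\zeta$.

In Section~\ref{sec:further}, if $y$ is stable and $D>\zeta$, we increase $t$ by $\tau$. The ratios $\rho_v\le1/\ell$ stay fixed, and $D$ changes by $O(n\tau)\le\zeta/2$. By Lemma~\ref{lem:stable}, $\Phi$ again grows by at least $\tau\zeta$.

We always have $\Phi\le\sum_v(2\omega_vy_v-y_v^2)\le n$. At most $n$ sets $P$ are chosen, and together they lower $\Phi$ by $O(n)$. So there are $O(n/(\tau\zeta))$ steps in all. Each set $P$ is found by enumerating $O(n^b)$ candidates. The irrational quantities of Section~\ref{sec:further} need only be evaluated to inverse polynomial accuracy, which affects only the $o(1)$ terms.

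\end{document}
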